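\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{tikz-cd}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{const}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cat}{\mathcal{C}\!\mathit{at}}
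\newcommand{\sset}{\mathit{s}\mathcal{S}\!\mathit{et}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\spsh}{\sset^{\Theta_n^{\op}}}
\newcommand{\h}{\mathrm{h}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\act}{act}
\DeclareMathOperator*{\colim}{colim}

\keywords{$(\infty,n)$-categories, homotopy categories, rigidity, complete Segal $\Theta_n$-spaces, complicial sets, acyclic maps}
\subjclass[2020]{18N65; 55U35; 18N40; 55P20}

\begin{document}

\title{Rigidity of the homotopy category of $(\infty,n)$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the homotopy theory of $(\infty,n)$-categories is determined by its homotopy category, regarded as a category with no further structure. As an application, we show that the only self-equivalences of this category are the $2^n$ dualities, which for $n=0$ is the ``inspiring assumption'' of Grothendieck's \emph{Pursuing Stacks}.
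\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The notion of an $(\infty,n)$-category has many implementations, and much of the foundational literature is about deciding whether two of them agree. For Rezk's complete Segal $\Theta_n$-spaces \cite{Rezk} and Verity's $n$-complicial sets \cite{Verity}, Ozornova--Rovelli \cite{OR} constructed a Quillen pair, and Loubaton \cite{Loubaton} proved that the two homotopy theories are equivalent. To\"en \cite{Toen} for $n=1$ and Barwick--Schommer-Pries \cite{BSP} for all finite $n$ characterized the $\infty$-category $\cat_{(\infty,n)}$ by a list of axioms, and showed that its only automorphisms are the $2^n$ dualities.

All these results take a whole homotopy theory as their input. The comparison problem was first posed with much less. Grothendieck \cite[\S28]{PS} regarded a category with weak equivalences as a model for homotopy types if its ordinary localization is equivalent to the homotopy category of spaces. To make such comparisons canonical, he introduced the \emph{inspiring assumption} that every self-equivalence of this category is uniquely isomorphic to the identity. Similarly, Baez--Dolan \cite[after Def.~60]{BD} proposed to consider two definitions of weak $n$-category the same if their homotopy categories are equivalent. As far as we know, Grothendieck's assumption has remained open, and so has the question of whether these criteria determine the homotopy theory. This paper settles both.

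\begin{thmalph}\label{ThmA}
Let $0\le n\le\infty$, and let $\cC$ be a locally small $\infty$-category with finite limits and finite colimits. Every equivalence of ordinary categories $\h\cat_{(\infty,n)}\simeq\h\cC$ lifts to an equivalence of $\infty$-categories $\cat_{(\infty,n)}\simeq\cC$, and the space of lifts is contractible.
\end{thmalph}

We prove this as Theorems \ref{rigidity} and \ref{uniqueness}, which also cover weak $n$-categories and homotopy $n$-types for $n\ge1$. The given equivalence is not assumed to respect mapping spaces, suspensions or cofiber sequences. In terms of model categories, every equivalence from the homotopy category of $\Theta_n$-spaces to that of an arbitrary model category is the derived functor of a Quillen equivalence (Corollary \ref{quillen}). We deduce the following as Corollary \ref{automorphisms}.

\begin{thmalph}\label{ThmB}
For finite $n$, the groupoid of self-equivalences of the ordinary category $\h\cat_{(\infty,n)}$ is equivalent to the discrete group $(\Z/2)^n$ of dualities. In particular, Grothendieck's inspiring assumption holds.
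\end{thmalph}

The main step towards Theorem \ref{ThmA} is to recognize mapping spaces among the functors defined on the homotopy category. This is Theorem \ref{adjunction}, which for spaces specializes as follows.

\begin{thmalph}\label{ThmC}
A left adjoint endofunctor of the homotopy category of spaces that preserves the point is isomorphic either to the identity or to $\pi_0$.
\end{thmalph}

We first treat aspherical spaces, using the monodromy of wreath products to recover fundamental groups from unpointed homotopy classes. We then pass to all spaces using the theorem of Kan--Thurston \cite{KT}. A proper class of test objects is needed here, since Arlin--Christensen \cite{AC} showed that no set of spaces detects isomorphisms in the homotopy category.

The closest earlier results keep more structure than the homotopy category. The analog of Grothendieck's assumption for derivators follows from work of Heller \cite{Heller} and Cisinski \cite{CisinskiDer}, and Arlin \cite{Arlin} recovers a small quasi-category from its prederivator. Schwede's rigidity theorem \cite{Schwede} recovers the homotopy theory of spectra from the stable homotopy category together with its triangulation. Theorem \ref{ThmA} for $n=0$ is an unstable counterpart of it.

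\section{Homotopy categories and aspherical spaces}

We collect some facts on the passage from an $\infty$-category to its homotopy category, and we show that aspherical spaces are dense in the homotopy category of spaces.

\subsection{Homotopy categories}

We denote by $\cS$ the $\infty$-category of spaces, by $\h\cC$ the homotopy category of an $\infty$-category $\cC$, and by $[X,Y]$ the hom-sets of $\h\cC$. Maps are unpointed unless we say otherwise, and equations between maps are meant in the homotopy category. A map is \emph{constant} if it factors through the terminal object $*$. Categories of functors between large categories are formed in a larger universe.

\begin{defn}
A map $A\to B$ in an $\infty$-category is an \emph{epimorphism} if $\Map(B,X)\to\Map(A,X)$ is an inclusion of path components for all $X$.
\end{defn}

\begin{rmk}\label{epipushout}
Epimorphisms are closed under composition and coproducts, and they are epimorphisms in the homotopy category. If $A\to B$ is an epimorphism, then so is any pushout $C\to C\amalg_AB$, and a map $C\to X$ factors through $C\amalg_AB$ if and only if its restriction to $A$ factors through $B$. In particular, such a pushout is characterized by a universal property in the homotopy category.
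\end{rmk}

\begin{thm}[{\cite[\S7.6]{Cisinski}}]\label{approximation}
Let $\Psi$ be a functor between $\infty$-categories with finite limits. If $\Psi$ preserves finite limits and $\h\Psi$ is an equivalence, then $\Psi$ is an equivalence.
\end{thm}

The argument for the next lemma is that of Nguyen--Raptis--Schrade \cite[\S2]{NRS}.

\begin{lem}\label{coproducts}
Let $\cC$ be a locally small $\infty$-category with finite limits. Every small coproduct in $\h\cC$ is a coproduct in $\cC$.
\end{lem}

\begin{proof}
Let $X$ be the coproduct of the $X_i$ in $\h\cC$. The $\infty$-category $\cE$ of elements of the left exact functor $\prod_i\Map(X_i,-)$ has finite limits, and $X$ defines an object $x$ of $\cE$. This object maps to every object. Its endomorphisms are invertible, because they lie over maps homotopic to $\id_X$. Given two maps $x\to y$, we can map $x$ to their equalizer, so they become homotopic after precomposition with an automorphism of $x$. Hence they are homotopic. Applying this to the cotensors $y^{S^k}$ shows that $\Map_{\cE}(x,y)$ is contractible, so $x$ is initial.
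\end{proof}

\subsection{Aspherical spaces}

\begin{notn}
We denote by $\cA\subseteq\h\cS$ the full subcategory on the classifying spaces $B\Pi$ of discrete groups. Its morphisms are the conjugacy classes of homomorphisms.
\end{notn}

A map of spaces is \emph{acyclic} if its homotopy fibers have the integral homology of a point. Acyclic maps are stable under pullback.

\begin{thm}\label{KanThurston}
Let $K$ be a connected space.
\begin{enumerate}[leftmargin=*]
\item \textnormal{(\cite{KT})} There is a group $\Pi$ and an acyclic map $B\Pi\to K$.
\item \textnormal{(\cite{HH,Raptis})} An acyclic map $r\colon K'\to K$ is an epimorphism in $\cS$. A map out of $K'$ factors through $r$ if and only if it kills the kernel of $\pi_1r$.
\end{enumerate}
\end{thm}

\begin{prop}\label{density}
Let $K$ and $K'$ be spaces. Every natural transformation $\tau\colon[-,K]\to[-,K']$ of presheaves on $\cA$ is induced by a unique map $K\to K'$ in $\h\cS$.
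\end{prop}

\begin{proof}
Since the objects of $\cA$ are connected, we may assume that $K$ is connected. Choose an acyclic map $r\colon B\Pi\to K$. If $\ell\colon S^1\to B\Pi$ is such that $r\ell$ is constant, then $\tau(r)\ell=\tau(r\ell)$ is constant by naturality. So there is a unique $f\colon K\to K'$ with $fr=\tau(r)$.

Let $g\colon BH\to K$ be any map. The projection $BH\times_KB\Pi\to BH$ is acyclic. In particular its source is connected, and receives an acyclic map from some $BH'$. We obtain an epimorphism $a\colon BH'\to BH$ and a map $b\colon BH'\to B\Pi$ with $ga=rb$. Then
\[\tau(g)a=\tau(ga)=\tau(rb)=frb=fga,\]
so $\tau(g)=fg$, as desired.
\end{proof}

The following is in the spirit of Schupp's characterization of inner automorphisms \cite{Schupp}.

\begin{lem}\label{endomorphisms}
Let $\phi$ be a natural endomorphism of the identity of $\cA$. If $\phi_{S^1}$ is not constant, then $\phi$ is the identity.
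\end{lem}

\begin{proof}
Let $d\ne0$ be the degree of $\phi_{S^1}$. Given a group $\Pi$, let $M=\Z^\Pi$ with the translation action, and let $\Lambda=M\rtimes\Pi$. By naturality for the projections $M\to\Z$, the map $\phi_{BM}$ is multiplication by $d$. By naturality for $M\to\Lambda$, we can represent $\phi_{B\Lambda}$ by an endomorphism $\psi$ that is multiplication by $d$ on $M$. For $g\in\Lambda$, the elements $g$ and $\psi(g)$ then act in the same way on $dM$. As $\Pi$ acts faithfully on $dM$, they have the same image in $\Pi$. Naturality for the split surjection $\Lambda\to\Pi$ now gives $\phi_{B\Pi}=\id$.
\end{proof}

\section{\texorpdfstring{$(\infty,n)$}{(infinity,n)}-categories and gaunt resolutions}

We recall the definition of $(\infty,n)$-categories by means of $\Theta_n$-spaces. We then discuss the two constructions that we need: homotopy orbits, and resolutions by strict $n$-categories.

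\subsection{\texorpdfstring{$\Theta_n$}{Theta-n}-spaces}

Let $\Theta_n$ be Joyal's cell category, with $\Theta_\infty=\bigcup_n\Theta_n$, and let $\cP(\Theta_n)$ be the $\infty$-category of presheaves of spaces on it. Then $\cat_{(\infty,n)}\subseteq\cP(\Theta_n)$ is the full subcategory of objects that are local for the Segal and completeness maps. For $n\le m<\infty$, the subcategory $\cat_{(m,n)}$ consists of the objects in which the space of $n$-cells with any given boundary is $(m-n)$-truncated. These are reflective subcategories of $\cP(\Theta_n)$, they contain the representables, and they are cartesian closed. See \cite{Rezk} for finite $n$ and \cite{LoubatonTheory} for $n=\infty$, where we obtain the limit of the $\cat_{(\infty,k)}$ along the core functors (cf.~\cite{ORW}).

\begin{notn}\label{notationX}
For the rest of the paper we fix $0\le n\le m\le\infty$ with $m\ge1$, and we set
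\[\cX\coloneqq\cat_{(m,n)}.\]
Mapping spaces without a subscript are those of $\cX$ or of $\cS$. We denote by $\gamma\colon\spsh\to\cX$ the localization functor from the ordinary category of simplicial presheaves on $\Theta_n$.
\end{notn}

The case $n=0$ is that of $m$-truncated spaces, and the case $m=n$ is that of weak $n$-categories. We regard spaces as constant presheaves. A space lies in $\cX$ if and only if it is $m$-truncated, so $\cA\subseteq\h\cX$. For a space $K$ in $\cX$ we have $[T\times K,X]\cong[K,\Map(T,X)]$.

\begin{defn}
The \emph{classifying space} $|V|$ of a presheaf $V$ is its colimit, so that $\Map(V,K)\simeq\Map(|V|,K)$ for every space $K$. We say that $V$ is \emph{connected}, resp.~\emph{weakly contractible}, if $|V|$ is connected, resp.~contractible.
\end{defn}

Representable presheaves are weakly contractible, and every object of $\cX$ is a coproduct of connected ones.

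\subsection{Homotopy orbits}

Let $\Pi$ be a group. A \emph{$\Pi$-object} is a functor $Y\colon B\Pi\to\cX$. Its colimit in $\cP(\Theta_n)$ fits into a fiber sequence
\[Y\xrightarrow{\ i\ }Y_{h\Pi}\longrightarrow B\Pi.\]
For $X$ in $\cX$ we denote by $X^\Pi$ the coinduced $\Pi$-object, which is the product of copies of $X$ permuted by $\Pi$.

\begin{rmk}\label{descent}
The construction $Y\mapsto Y_{h\Pi}$ is an equivalence from $\Pi$-objects to $\cX_{/B\Pi}$, with inverse given by the fiber. Indeed, the analogous statement holds in $\cP(\Theta_n)$. Moreover, $\cX$ is defined by locality for maps between presheaves whose classifying spaces are contractible or equivalent to $S^{m+1}$. For such a presheaf $A$ we have $\Map(A,B\Pi)\simeq B\Pi$. Hence a presheaf over $B\Pi$ is local if and only if its fiber is.
\end{rmk}

\begin{lem}\label{covering}
Let $Y$ be a $\Pi$-object and $V$ a connected object of $\cX$. A map $V\to Y_{h\Pi}$ lifts to $Y$ if and only if its composite to $B\Pi$ is constant. Two maps $V\to Y$ agree in $Y_{h\Pi}$ if and only if they lie in the same $\Pi$-orbit of $[V,Y]$.
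\end{lem}

\begin{proof}
The fiber of $\Map(V,Y_{h\Pi})\to\Map(V,B\Pi)$ over the constant map is $\Map(V,Y)$, and the component of the constant map is $B\Pi$.
\end{proof}

\begin{lem}\label{doublecosets}
Let $\Pi\subseteq\Lambda$ be a subgroup, and let $\delta\in\Lambda$ satisfy $\Pi\cap\delta^{-1}\Pi\delta=1$. Let $Y$ be a $\Lambda$-object, $U\to V$ a map of connected objects, and $\varepsilon\in[U,Y]$ an element with trivial stabilizer in $\Lambda$. Suppose that two maps $a_1,a_2\colon V\to Y_{h\Pi}$ agree in $Y_{h\Lambda}$, and that
\[a_1|_U=i\varepsilon\quad\text{and}\quad a_2|_U=i\delta\varepsilon.\]
Then the composite of $a_1$ with $Y_{h\Pi}\to B\Pi$ is constant.
\end{lem}

\begin{proof}
Write $\Pi_g=\Pi\cap g^{-1}\Pi g$. The double coset decomposition of $B\Pi\times_{B\Lambda}B\Pi$ gives
\[Y_{h\Pi}\times_{Y_{h\Lambda}}Y_{h\Pi}\simeq\coprod_{\Pi g\Pi}Y_{h\Pi_g},\]
and on the summand indexed by $g$ the two projections restrict to $i$ and $ig$ on $Y$. The pair $(a_1,a_2)$ lifts to one summand, say that of $g$. The composite $U\to B\Pi_g$ becomes constant in $B\Pi$, so it is constant. Hence there is $u\colon U\to Y$ with $iu=i\varepsilon$ and $igu=i\delta\varepsilon$. By Lemma \ref{covering}, we have $u=h\varepsilon$ and $gu=h'\delta\varepsilon$ for some $h,h'\in\Pi$. The assumption on $\varepsilon$ gives $gh=h'\delta$. So $\Pi_g$ is trivial, and the claim follows.
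\end{proof}

The following example will be used twice to exclude degenerate behavior.

\begin{notn}\label{testobject}
Fix a non-trivial group $\Gamma$ for which $B\Gamma$ is acyclic (see e.g.~\cite{BDH}). Let $\Z$ act on $E\coloneqq B\Gamma\times B\Gamma$ through the swap $\sigma$. We have a fiber sequence $E\xrightarrow{i}E_{h\Z}\to S^1$.
\end{notn}

\begin{lem}\label{torus}
Let $E\xrightarrow{a}V\xrightarrow{b}E_{h\Z}$ be a factorization of $i$ in $\h\cX$ with $a\sigma=a$. Then the composite $V\to E_{h\Z}\to S^1$ is not constant.
\end{lem}

\begin{proof}
Otherwise $b=ib'$ for some $b'\colon V\to E$. By Lemma \ref{covering} we have $b'a=\sigma^k$ for some $k$, and $a\sigma=a$ implies $\sigma=\id$. But the swap is not an inner automorphism of $\Gamma\times\Gamma$.
\end{proof}

\subsection{Transformations between mapping spaces}

The functor $\Map(T,-)\colon\h\cX\to\h\cS$ satisfies the following substitute for the Yoneda lemma.

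\begin{prop}\label{yoneda}
Let $T$ and $T'$ be weakly contractible objects of $\cX$, and let $\tau\colon\Map(T,-)\to\Map(T',-)$ be a natural transformation of functors $\h\cX\to\h\cS$. Let $t\colon T'\to T$ be the map that induces $\pi_0\tau$. If $\tau_{S^1}$ is not constant, then $\tau=t^*$.
\end{prop}

\begin{proof}
Applying $[B\Pi,-]$ and the Yoneda lemma in $\h\cX$, we obtain maps
\[T'\times B\Pi\to T\times B\Pi,\]
natural in $B\Pi\in\cA$. By naturality for $B\Pi\to*$, the first component is $t\circ\pr_1$. Since $T'$ is weakly contractible, the second component is $\phi_{B\Pi}\circ\pr_2$ for a natural endomorphism $\phi$ of the identity of $\cA$. The map $\tau_{S^1}$ is a map between circles of the same degree as $\phi_{S^1}$, so $\phi=\id$ by Lemma \ref{endomorphisms}. Thus $\tau$ and $t^*$ agree after applying $[B\Pi,-]$, and we conclude by Proposition \ref{density}.
\end{proof}

\begin{rmk}
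The last hypothesis is needed, because the composites $K\to\pi_0K\to K$ form a natural endomorphism of the identity of $\h\cS$.
\end{rmk}

\subsection{Gaunt resolutions}

A strict $n$-category is \emph{gaunt} if all its invertible cells are identities. The cellular nerve embeds the ordinary category of gaunt $n$-categories fully faithfully into $\cX$, and $\Map(T,G)$ is discrete for every gaunt $G$ and every $T$ (see \cite{BSP,Rezk}).

\begin{prop}\label{resolution}
Let $n\ge1$. There are a span of gaunt $n$-categories
\[G_A\longleftarrow G'_A\longrightarrow G''_A\]
and a map $r_A\colon G_A\to\gamma A$, both natural in $A\in\spsh$, with the following properties.
\begin{enumerate}[leftmargin=*]
\item The map $G'_A\to G''_A$ is a coproduct of epimorphisms of $\cX$ between weakly contractible objects.
\item The map $r_A$ is an epimorphism of $\cX$. A map $G_A\to X$ factors through $r_A$ if and only if its restriction to $G'_A$ factors through $G''_A$.
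\end{enumerate}
\end{prop}

The proof adapts the familiar presentation of a quasi-category as a localization of its category of simplices (see \cite{Stevenson}), and is given in Appendix \ref{appendix}.

\section{Adjunctions between homotopy categories}

In this section we characterize the functors $\Map(T,-)$ using only the ordinary category $\h\cX$.

\subsection{Recognition of mapping spaces}

\begin{thm}\label{adjunction}
Let $L\colon\h\cS\rightleftarrows\h\cX\colon R$ be an adjunction of ordinary categories. Suppose that
\begin{enumerate}[leftmargin=*]
\item the object $T\coloneqq L(*)$ is weakly contractible, and
\item there is a connected space $Q$ in $\cX$ for which $RQ$ is not contractible.
\end{enumerate}
Then there is a natural isomorphism $R\cong\Map(T,-)$ that induces the adjunction bijection $\pi_0RX\cong[T,X]$.
\end{thm}

The proof occupies the remaining subsections. We start with a lemma that only uses the first hypothesis.

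\begin{lem}\label{connected}
The functor $R$ sends connected spaces to connected spaces, and the functor $L$ sends connected spaces to connected objects.
\end{lem}

\begin{proof}
For a space $K$ in $\cX$ we have $\pi_0RK\cong[T,K]\cong\pi_0K$, which proves the first claim.

In particular $R\{0,1\}$ has two components $C_0$ and $C_1$. Since $R$ preserves products, the multiplication of $\{0,1\}$ induces a map $C_0\times C_0\to C_0$. This map is constant on both axes, so it vanishes on homotopy groups. It is also the identity on the diagonal. Hence $C_0$ is contractible, and so is $C_1$ by symmetry. For a connected space $K$, the set $[LK,\{0,1\}]\cong[K,R\{0,1\}]$ therefore has exactly two elements, which means that $LK$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}, assuming Theorem \ref{adjunction}]
Take $\cX=\cS$. If the second hypothesis holds, then $R\cong\id$. Otherwise, every map from a connected space $K$ to a space $RX$ is constant, because its transpose lands in one component of $X$ by Lemma \ref{connected}. So $R\c\pi_0$, and the endofunctor $\pi_0$ of $\h\cS$ is its own left adjoint.
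\end{proof}

\subsection{Monodromy}

The functor $R$ is not assumed to preserve fiber sequences. We show that it does preserve certain split ones.

\begin{rmk}\label{Rcovering}
Let $Y$ be a $\Pi$-object. Then $\Pi$ acts on $RY$ in $\h\cS$, and we write $g$ for $Rg$. By Lemmas \ref{covering} and \ref{connected}, the following hold for every connected space $K$.
\begin{enumerate}[leftmargin=*]
\item A map $K\to R(Y_{h\Pi})$ lifts to $RY$ if and only if its composite to $RB\Pi$ is constant.
\item Two maps $K\to RY$ agree in $R(Y_{h\Pi})$ if and only if they lie in the same $\Pi$-orbit.
\end{enumerate}
\end{rmk}

We choose a base point in each of the connected spaces $RB\Pi$. For each homomorphism $\phi$ we choose a pointed representative of $RB\phi$, and we write $\phi_*$ for its effect on homotopy groups.

\begin{defn}
Let $Y$ be a $\Pi$-object. A \emph{split component} for $Y$ is a component $Z$ of $R(Y_{h\Pi})$ such that $Z\to RB\Pi$ has a section up to homotopy. Let $F$ be the homotopy fiber of this map. A \emph{chart} for $Z$ is a lift $e\colon F\to RY$ of the map $F\to R(Y_{h\Pi})$.

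The loop space of $RB\Pi$ acts on $F$, and we write $z\colon F\to F$ for the monodromy of $z\in\pi_1RB\Pi$. Given a chart $e$, we say that $z$ \emph{acts through} $g\in\Pi$ if $ez=ge$.
\end{defn}

The fiber $F$ is connected, so by Remark \ref{Rcovering} charts exist and form one $\Pi$-orbit. Replacing $e$ by $he$ replaces $g$ by $hgh^{-1}$. If $Y$ is a connected space with a homotopy fixed point, then $R(Y_{h\Pi})$ is itself a split component.

\begin{lem}\label{monodromy}
Let $Z$ be a split component for $Y$, with fiber $F$ and chart $e$.
\begin{enumerate}[leftmargin=*]
\item The chart is an equivalence from $F$ to a component of $RY$.
\item For each component $\Omega_z$ of $\Omega RB\Pi$ there is $g\in\Pi$ such that
\[e\circ\act=ge\circ\pr\colon\Omega_z\times F\to RY.\]
In particular, every $z\in\pi_1RB\Pi$ acts through some $g\in\Pi$.
\item If $Y$ is a connected space, then for every $g\in\Pi$ some $z$ acts through $g$.
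\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $C$ be the component in which $e$ lands, and let $k\ge1$. Because of the section, the composite $\pi_kF\to\pi_kC\to\pi_kZ$ is an isomorphism onto the kernel of $\pi_kZ\to\pi_kRB\Pi$. By Remark \ref{Rcovering}(1), the second map lands in this kernel. By Remark \ref{Rcovering}(2), a sphere in $C$ that becomes constant in $Z$ is a translate of a constant map, so the second map is injective. Hence the first map is bijective.

(2) The action and the projection agree in $Z$, and $\Omega_z\times F$ is connected. So Remark \ref{Rcovering}(2) applies.

(3) Here $e$ is an equivalence, and the self-maps $\id$ and $e^{-1}ge$ of $F$ agree in $Z$. They therefore lift to a map
\[F\to F\times_ZF\simeq\Omega RB\Pi\times F,\]
whose composites with $\pr$ and $\act$ are $\id$ and $e^{-1}ge$. This map lands in some $\Omega_z\times F$. If $g'$ is the element given by (2) for $z$, we obtain $ge=g'e=ez$.
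\end{proof}

\begin{lem}\label{naturality}
Let $\phi\colon\Pi\to\Pi'$ be a homomorphism and $f\colon Y\to Y'$ a $\phi$-equivariant map, where $Y'$ is a connected space with a homotopy fixed point for $\Pi'$. Let $Z$ be a split component for $Y$ with chart $e$. Choose a homotopy that fills the square
\[
\begin{tikzcd}
Z\arrow[r]\arrow[d]&R(Y'_{h\Pi'})\arrow[d]\\
RB\Pi\arrow[r]&RB\Pi',
\end{tikzcd}
\]
and let $\kappa\colon F\to F'$ be the induced map of fibers. Then there is a chart $e'$ with $e'\kappa=Rf\circ e$. If moreover $Rf\circ e$ has a section and $z$ acts through $g$, then $\phi_*z$ acts through $\phi(g)$.
\end{lem}

\begin{proof}
For any chart $e'$, the maps $e'\kappa$ and $Rf\circ e$ agree in $R(Y'_{h\Pi'})$. By Remark \ref{Rcovering}(2) we can translate $e'$ to make them equal. Since $\kappa$ commutes with monodromy, we have
\[e'(\phi_*z)\kappa=e'\kappa z=Rf\circ ez=Rf\circ ge=\phi(g)e'\kappa.\]
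The chart $e'$ is an equivalence, so $\kappa$ has a section and can be canceled.
\end{proof}

\begin{const}
The $\Pi$-space $Q^\Pi$ is connected and has a homotopy fixed point. Since $R$ preserves products, $R(Q^\Pi)$ is $(RQ)^\Pi$ with the permutation action. This action is faithful in $\h\cS$: if two different projections were homotopic, restricting to one axis would show that $RQ$ is contractible.

Fix a chart for $Q^\Pi$. By Lemma \ref{monodromy}, every $z$ acts through a unique element $\mu(z)$, and this defines a surjective homomorphism
\[\mu=\mu_\Pi\colon\pi_1RB\Pi\to\Pi.\]
We also write $\mu\colon RB\Pi\to B\Pi$ for the corresponding map in $\h\cS$. It does not depend on the chart.
\end{const}

\begin{lem}\label{mu}
Let $Y$ be a $\Pi$-object.
\begin{enumerate}[leftmargin=*]
\item Every split component for $Y\times Q^\Pi$ has a chart for which each $z$ acts through $\mu(z)$.
\item If $Y$ is a connected space with a homotopy fixed point, then $R(Y_{h\Pi})$ has such a chart as well.
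\item The maps $\mu\colon RB\Pi\to B\Pi$ are natural in $B\Pi\in\cA$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A chart $e$ identifies the fiber with $C\times(RQ)^\Pi$ for a component $C$ of $RY$, and the projection to $(RQ)^\Pi$ has a section. Apply Lemma \ref{naturality} to $Y\times Q^\Pi\to Q^\Pi$. The resulting chart for $Q^\Pi$ is the translate of the fixed one by some $h$. So if $z$ acts through $g$ for $e$, then $g=h\mu(z)h^{-1}$. The chart $h^{-1}e$ is as required.

(2) Apply (1), and then Lemma \ref{naturality} to $Y\times Q^\Pi\to Y$.

(3) Given $\phi\colon\Pi\to\Pi'$, regard $Q^{\Pi'}$ as a $\Pi$-space and choose a chart for it as in (2). Lemma \ref{naturality} for the identity of $Q^{\Pi'}$ shows that $\mu_{\Pi'}\phi_*$ is conjugate to $\phi\mu_\Pi$.
\end{proof}

\subsection{The right adjoint on aspherical spaces}

We now show that monodromy detects all of $RB\Pi$.

\begin{prop}\label{Raspherical}
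For every group $\Pi$, the map $\mu\colon RB\Pi\to B\Pi$ is an equivalence.
\end{prop}

\begin{proof}
We know that $\mu$ is surjective on $\pi_1$. Let $z\in\pi_kRB\Pi$, where either $k\ge2$, or $k=1$ and $\mu(z)=1$. We have to show that $z$ is trivial.

Let $M=\Z^\Pi$ and $\Lambda=M\rtimes\Pi$, with inclusion $j\colon\Pi\to\Lambda$ and retraction $q\colon\Lambda\to\Pi$. Let $\delta\in M$ be the characteristic function of $1\in\Pi$. Its stabilizer is trivial, so $\Pi\cap\delta^{-1}\Pi\delta=1$. Let $N$ be the kernel of $q_*\colon\pi_1RB\Lambda\to\pi_1RB\Pi$.

\emph{Step 1: the group $N$ fixes $j_*z\in\pi_kRB\Lambda$.} We have $B\Lambda=(BM)_{h\Pi}$. By Lemma \ref{monodromy}(1), we can regard $RB\Lambda\to RB\Pi$ as a fibration with fiber $RBM$ and section $RBj$, and $N$ is the fundamental group of the fiber. We claim that its pullback along $z\colon S^k\to RB\Pi$ is trivial. For $k=1$, the monodromy of $z$ is the identity by Lemma \ref{mu}(2). For $k\ge2$, the clutching map factors as
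\[S^{k-1}\to\Omega_1\to\Map(RBM,RBM),\]
where $\Omega_1$ is the component of the constant loop, and the second map is constant by Lemma \ref{monodromy}(2).

It follows that both $j_*z$ and $N$ come from $S^k\times RBM$, with $N$ coming from the second factor. Since $R$ preserves products, $RBM$ is a connected H-space. So $\pi_1RBM$ acts trivially on $\pi_k(S^k\times RBM)$, and Step 1 follows.

\emph{Step 2: choice of an element of $N$.} Let $Y=Q^\Lambda$. By Lemma \ref{naturality} for $j$ and $\id_Y$, there is a square
\[
\begin{tikzcd}
R(Y_{h\Pi})\arrow[r]\arrow[d]&R(Y_{h\Lambda})\arrow[d]\\
RB\Pi\arrow[r]&RB\Lambda
\end{tikzcd}
\]
and there are charts that identify the induced map of fibers with the identity of $RY$. In particular, the square is homotopy cartesian. For the chart on the right, the monodromy is given by a conjugate of $\mu_\Lambda$. By Lemma \ref{mu}(3) and the surjectivity of $\mu_M$, this conjugate maps $N$ onto the normal subgroup $M$. We can therefore choose $w\in N$ that acts through $\delta$.

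\emph{Step 3: the class $z$ is trivial.} The loop $w$ defines a point of $RB\Pi\times_{RB\Lambda}RB\Pi$. Let $P$ be its component, and let $\widetilde P$ be the preimage of $P$ in
\[R(Y_{h\Pi})\times_{R(Y_{h\Lambda})}R(Y_{h\Pi}).\]
By Step 2, the map $\widetilde P\to P$ is a pullback of $R(Y_{h\Lambda})\to RB\Lambda$. So it has a section, its fiber over $w$ is $RY$, and $\widetilde P$ is connected. The two projections $\widetilde P\to R(Y_{h\Pi})$ agree in $R(Y_{h\Lambda})$. On the fiber they differ by the monodromy of $w$, so they restrict to $Ri$ and $Ri\circ\delta$.

We apply Lemma \ref{doublecosets} to their transposes, with $U=LRY$, $V=L\widetilde P$ and $\varepsilon\colon LRY\to Y$ the counit. The objects $U$ and $V$ are connected by Lemma \ref{connected}, and $\varepsilon$ has trivial stabilizer because $\Lambda$ acts faithfully on $RY$. We conclude that the composite of $\widetilde P\to P$ with the first projection $P\to RB\Pi$ is constant. Using the section, we see that $P\to RB\Pi$ is constant.

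Finally, by Step 1 there is a free homotopy from $j_*z$ to itself during which the base point runs through $w$. This is a map $S^k\to P$ whose first projection is $z$. Hence $z$ is trivial.
\end{proof}

\subsection{The left adjoint on aspherical spaces}

Let $c\colon LB\Pi\to B\Pi$ be the transpose of $\mu^{-1}$, and let $t\colon LB\Pi\to L(*)=T$ be induced by $B\Pi\to*$. Both maps are natural in $B\Pi\in\cA$.

\begin{prop}\label{Laspherical}
For every group $\Pi$, the map $(t,c)\colon LB\Pi\to T\times B\Pi$ is an equivalence.
\end{prop}

\begin{proof}
Let $\widetilde V$ be the fiber of $c$, and let $\tilde t\colon\widetilde V\to T$ be the restriction of $t$. By Remark \ref{descent} it suffices to show that $\tilde t$ is an equivalence. The base point of $B\Pi$ induces a section $T\to LB\Pi$ of $t$. It lifts to $\widetilde V$ because $T$ is weakly contractible, so $\tilde t$ has a right inverse.

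To find a left inverse, let $X=\widetilde V\times Q$, and let $u\colon\widetilde V\to X$ be the inclusion at a point of $Q$. It suffices to factor $u$ through $\tilde t$. By adjunction, $u$ corresponds to an equivariant map $\tilde u\colon\widetilde V\to X^\Pi$, hence to a map
\[\bar u\colon LB\Pi\to(X^\Pi)_{h\Pi}\]
over $B\Pi$. We identify $RB\Pi$ with $B\Pi$ via $\mu$. The transpose of $\bar u$ is then a section of a split component $Z$ for $X^\Pi=\widetilde V^\Pi\times Q^\Pi$.

By Lemma \ref{mu}(1), the fiber $F$ of $Z$ has a chart $e\colon F\to(RX)^\Pi$ that is $\Pi$-equivariant in $\h\cS$. Its image is a $\Pi$-invariant component, so it is $C^\Pi$ for a component $C$ of $RX$. The map $\pr_1\circ e\colon F\to C$ induces a coherently equivariant map from $F$ to the coinduced space $C^\Pi$. Its underlying map is $e$, so it is an equivalence. The space of sections of $Z\to B\Pi$ is therefore
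\[F^{h\Pi}\simeq(C^\Pi)^{h\Pi}\simeq C,\]
and in particular it is connected.

Let $x\colon T\to X$ correspond to $C\in\pi_0RX$, and let $\Delta\colon X\to X^\Pi$ be the diagonal. Consider the composite
\[\bar x\colon LB\Pi\xrightarrow{(xt,c)}X\times B\Pi\xrightarrow{\Delta_{h\Pi}}(X^\Pi)_{h\Pi}.\]
Its transpose is again a section, and restricting to the base point shows that it lands in $Z$. Hence $\bar u=\bar x$. Restricting to $\widetilde V$ gives $i\tilde u=i\Delta x\tilde t$. By Lemma \ref{covering}, on each connected summand of $\widetilde V$ the map $\tilde u$ is a translate of $\Delta x\tilde t$. Since $\Delta$ is invariant under translation, we have $\tilde u=\Delta x\tilde t$. Thus $u=x\tilde t$, as desired.
\end{proof}

\begin{proof}[Proof of Theorem \ref{adjunction}]
Proposition \ref{Laspherical} gives bijections
\[[B\Pi,RX]\cong[LB\Pi,X]\cong[T\times B\Pi,X]\cong[B\Pi,\Map(T,X)],\]
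natural in $B\Pi\in\cA$ and $X\in\h\cX$. By Proposition \ref{density} they come from an isomorphism $RX\cong\Map(T,X)$, natural in $X$. For the trivial group we recover the adjunction bijection.
\end{proof}

\section{Rigidity and Quillen equivalences with \texorpdfstring{$\Theta_n$}{Theta-n}-spaces}

We now use Theorem \ref{adjunction} to reconstruct the $\infty$-category $\cX$ of Notation \ref{notationX} from its homotopy category, and we draw the consequences for model categories.

\begin{thm}\label{rigidity}
Let $\cC$ be a locally small $\infty$-category with finite limits and finite colimits, and let $\Phi\colon\h\cX\to\h\cC$ be an equivalence of categories. Then there is an equivalence $\Psi\colon\cX\to\cC$ with $\h\Psi\cong\Phi$.
\end{thm}

Some assumption on $\cC$ is necessary, as the example $\cC=\h\cX$ shows. For the proof, we use $\Phi$ to identify $\h\cC$ with $\h\cX$.

\subsection{The mapping spaces of \texorpdfstring{$\cC$}{C}}

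By Lemma \ref{coproducts}, the $\infty$-category $\cC$ has small coproducts, hence all small colimits. So for each object $T$ there is an adjunction
\[-\otimes T\colon\h\cS\rightleftarrows\h\cX\colon\Map_{\cC}(T,-),\]
where $\otimes$ is the tensoring of $\cC$ over spaces. We check the second hypothesis of Theorem \ref{adjunction}.

\begin{lem}\label{nontrivial}
The space $\Map_{\cC}(*,S^1)$ is not contractible.
\end{lem}

\begin{proof}
Suppose that it is. Let $\Omega$ be the pullback $*\times_{S^1}*$ formed in $\cC$. It is a group object of $\h\cC=\h\cX$, and $[*,\Omega]$ is trivial. So the mapping space $\Map(*,\Omega)$ formed in $\cX$ is a connected H-space.

Recall the acyclic space $E$ from Notation \ref{testobject}. Its fundamental group is perfect, so by Theorem \ref{KanThurston}(2) every map from $E$ to a connected H-space is constant. Therefore both
\[\pi_0\Map_{\cC}(E,S^1)\cong[E,S^1]\quad\text{and}\quad\pi_1\Map_{\cC}(E,S^1)\cong[E,\Omega]\cong[E,\Map(*,\Omega)]\]
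are trivial.

Let $a\colon E\to V$ be the coequalizer of $\id$ and $\sigma$ formed in $\cC$. The map $i\colon E\to E_{h\Z}$ factors through $a$, because $i\sigma=i$. The space $\Map_{\cC}(V,S^1)$ is the homotopy equalizer of two self-maps of a simply connected space, so it is connected. Hence every map $V\to S^1$ is constant, contradicting Lemma \ref{torus}.
\end{proof}

\begin{prop}\label{mappingspaces}
For weakly contractible $T$ and arbitrary $X$ there are isomorphisms
\[\Map_{\cC}(T,X)\cong\Map(T,X)\]
in $\h\cS$. They are natural in $T$ and $X$, and induce the identity on $\pi_0$.
\end{prop}

\begin{proof}
The terminal object is a retract of $T$, so $\Map_{\cC}(T,S^1)$ is not contractible by Lemma \ref{nontrivial}. Theorem \ref{adjunction} gives isomorphisms that are natural in $X$.

Let $t\colon T'\to T$ be a map of weakly contractible objects. The identity of $\Map_{\cC}(*,S^1)$ factors through $\Map_{\cC}(t,S^1)$, so the latter map is not constant. By Proposition \ref{yoneda}, the isomorphisms identify $\Map_{\cC}(t,-)$ with $\Map(t,-)$.
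\end{proof}

\begin{cor}\label{transfer}
The following hold.
\begin{enumerate}[leftmargin=*]
\item The functors $\Map_{\cC}(\theta,-)$ for $\theta\in\Theta_n$ are jointly conservative.
\item For every gaunt $G$ and every $X$, the space $\Map_{\cC}(X,G)$ is discrete. So the ordinary category of gaunt $n$-categories is a full subcategory of $\cC$.
\item An epimorphism of $\cX$ between weakly contractible objects is an epimorphism of $\cC$.
\end{enumerate}
\end{cor}

\begin{proof}
Statements (1) and (3) are immediate from Proposition \ref{mappingspaces}. The same proposition shows that each $\Map_{\cC}(\theta,G)$ is discrete. By (1), the map from $G$ to its cotensor by the circle, formed in $\cC$, is then an equivalence. This gives (2).
\end{proof}

\subsection{The comparison functor}

\begin{prop}\label{comparison}
Let $n\ge1$. There is a functor $\Psi\colon\cX\to\cC$ with $\h\Psi\cong\id$.
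\end{prop}

\begin{proof}
By Corollary \ref{transfer}(2), the spans of Proposition \ref{resolution} define a functor from $\spsh$ to spans in $\cC$. Taking pushouts in $\cC$, we obtain a functor
\[\widetilde\Psi\colon\spsh\to\cC,\qquad\widetilde\Psi A=G_A\amalg_{G'_A}G''_A.\]
The map $G'_A\to G''_A$ is an epimorphism of $\cC$, by Corollary \ref{transfer}(3) and Lemma \ref{coproducts}. By Remark \ref{epipushout} and Proposition \ref{resolution}(2), the maps $G_A\to\widetilde\Psi A$ and $G_A\to\gamma A$ have the same universal property in $\h\cX$. So there is a unique isomorphism $\widetilde\Psi A\cong\gamma A$ under $G_A$. It is natural in $A$, because both maps are natural epimorphisms.

In particular, $\widetilde\Psi$ inverts every map that $\gamma$ inverts. It therefore factors as $\Psi\gamma$ for a functor $\Psi\colon\cX\to\cC$. Since $\h\cX$ is the ordinary localization of $\spsh$, the natural isomorphism above descends to an isomorphism $\h\Psi\cong\id$.
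\end{proof}

\begin{prop}\label{comparisonexact}
Every functor $\Psi\colon\cX\to\cC$ with $\h\Psi\cong\id$ is an equivalence.
\end{prop}

\begin{proof}
Consider the maps $\psi_{T,X}\colon\Map(T,X)\to\Map_{\cC}(\Psi T,\Psi X)$ induced by $\Psi$. We first show that $\psi_{*,S^1}$ is not constant. The map of $\Z$-objects $E\to*$ gives a commutative square in $\cC$
\[
\begin{tikzcd}
\colim_{B\Z}\Psi E\arrow[r]\arrow[d]&\Psi(E_{h\Z})\arrow[d]\\
\colim_{B\Z}\Psi(*)\arrow[r]&\Psi(S^1).
\end{tikzcd}
\]
The bottom map is the transpose of $\psi_{*,S^1}$ under the equivalence $B\Z\simeq\Map(*,S^1)$. If it were constant, the object $V=\colim_{B\Z}\Psi E$ would contradict Lemma \ref{torus}.

For $\theta\in\Theta_n$, the map $\psi_{*,S^1}$ is a retract of $\psi_{\theta,S^1}$, so the latter is not constant either. By Proposition \ref{mappingspaces} we can regard $\psi_{\theta,-}$ as a natural endomorphism of $\Map(\theta,-)\colon\h\cX\to\h\cS$ that induces the identity on $\pi_0$. It is the identity by Proposition \ref{yoneda}. Hence
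\[\psi_{\theta,-}\colon\Map(\theta,-)\to\Map_{\cC}(\Psi\theta,\Psi-)\]
is an equivalence of functors $\cX\to\cS$. By Corollary \ref{transfer}(1), it follows that $\Psi$ preserves finite limits. We conclude by Theorem \ref{approximation}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
For $n\ge1$, combine Propositions \ref{comparison} and \ref{comparisonexact}. For $n=0$, Proposition \ref{mappingspaces} shows that $\Map_{\cC}(*,-)$ takes values in $m$-truncated spaces and induces the identity on homotopy categories. It preserves finite limits, so it is an equivalence $\cC\to\cX$ by Theorem \ref{approximation}. We let $\Psi$ be its inverse.
\end{proof}

\subsection{Self-equivalences}

We write $\Aut$ for the space of self-equivalences of an $\infty$-category. For an ordinary category, this is the groupoid of self-equivalences and natural isomorphisms.

\begin{thm}\label{uniqueness}
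The map $\Aut(\cX)\to\Aut(\h\cX)$ is an equivalence of discrete spaces. Consequently, the space of lifts in Theorem \ref{rigidity} is contractible.
\end{thm}

\begin{proof}
The map is surjective on components by Theorem \ref{rigidity} for $\cC=\cX$.

Since $\cX$ is a reflective subcategory of $\cP(\Theta_n)$, restriction to $\Theta_n$ is fully faithful on colimit-preserving endofunctors of $\cX$. The objects of $\Theta_n$ are gaunt and have no non-trivial automorphisms, so $\Aut(\cX)$ is discrete. Mapping spaces between gaunt objects are discrete, so if a self-equivalence $\Psi$ satisfies $\h\Psi\cong\id$, then its restriction to $\Theta_n$ is equivalent to the inclusion. Hence $\Psi\simeq\id$, and the map is injective on components.

It remains to show that a natural automorphism $\alpha$ of the identity of $\h\cX$ is trivial. For $n=0$ this is Proposition \ref{yoneda} with $T=T'=*$. Let $n\ge1$. Then $\alpha$ is the identity on $\Theta_n$. By naturality it fixes all cells of a gaunt $n$-category, so it is the identity on gaunt objects. By Proposition \ref{resolution}, every object receives an epimorphism from a gaunt one, so $\alpha=\id$.

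Finally, after choosing an equivalence $\cC\simeq\cX$, the space of lifts of $\Phi$ is a homotopy fiber of $\Aut(\cX)\to\Aut(\h\cX)$.
\end{proof}

This completes the proof of Theorem \ref{ThmA}. For finite $n$, the space $\Aut(\cat_{(\infty,n)})$ is the discrete group $(\Z/2)^n$ of dualities by \cite{Toen,BSP}, and we obtain Theorem \ref{ThmB}.

\begin{cor}\label{automorphisms}
Let $n$ be finite. Every self-equivalence of $\h\cat_{(\infty,n)}$ is isomorphic to exactly one of the $2^n$ dualities, by a unique isomorphism. In particular, every self-equivalence of $\h\cS$ is uniquely isomorphic to the identity.\qed
\end{cor}

\subsection{The Quillen equivalence}

Let $n$ be finite. As in \cite{OR}, we denote by $\spsh_{(\infty,n)}$ the left Bousfield localization of the projective model structure at the Segal and completeness maps. It presents $\cat_{(\infty,n)}$. Model categories are assumed to have small limits, small colimits and functorial factorizations.

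\begin{cor}\label{quillen}
Let $\cM$ be a model category. Every equivalence of categories
\[\Phi\colon\Ho\big(\spsh_{(\infty,n)}\big)\to\Ho(\cM)\]
is isomorphic to the left derived functor of a Quillen equivalence $\spsh_{(\infty,n)}\rightleftarrows\cM$.
\end{cor}

\begin{proof}
The underlying $\infty$-category $\cC$ of $\cM$ is locally small and has finite limits and colimits \cite[Ch.~7]{Cisinski}. So $\Phi$ lifts to an equivalence $\Psi\colon\cat_{(\infty,n)}\to\cC$ by Theorem \ref{rigidity}. By \cite[\S7.9]{Cisinski}, the restriction of $\Psi$ to $\Theta_n$ is represented by a functor $D\colon\Theta_n\to\cM$. By \cite[Prop.~2.3]{Dugger}, there is a left Quillen functor $\widehat D$ from the projective model structure on $\spsh$ to $\cM$ whose restriction to $\Theta_n$ is naturally weakly equivalent to $D$.

The derived functor $\cP(\Theta_n)\to\cC$ preserves colimits and agrees with $\Psi$ on $\Theta_n$. It is therefore the composite of $\Psi$ with the reflection onto $\cat_{(\infty,n)}$. In particular it inverts the Segal and completeness maps, so $\widehat D$ is left Quillen for the localized model structure \cite[\S3.3]{Hirschhorn}. The resulting derived functor is $\Psi$, so $\widehat D$ is a Quillen equivalence that induces $\Phi$.
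\end{proof}

\begin{rmk}
By Loubaton's theorem \cite{Loubaton}, this applies to the model structure for saturated $n$-complicial sets. So there are exactly $2^n$ isomorphism classes of equivalences between the homotopy categories of complete Segal $\Theta_n$-spaces and of saturated $n$-complicial sets, and each of them is realized by a single Quillen equivalence.
\end{rmk}

\appendix

\section{Proof of Proposition \ref{resolution}}\label{appendix}

\begin{proof}[Proof of Proposition \ref{resolution}]
Regard $A$ as a presheaf of sets on $\Theta_n\times\Delta$. Let $J$ be its category of elements and $d\colon J\to\Theta_n$ the projection. The category $J$ is gaunt. In $\cP(\Theta_n\times\Delta)$, the presheaf $A$ is the colimit of the tautological $J$-diagram of representables. Applying geometric realization and the reflection onto $\cX$, we obtain a natural equivalence
\[\gamma A\simeq\colim_{j\in J}d(j).\]

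\emph{The span.} Let $G=G_A$ be the Grothendieck construction of $d$. This is the strict $n$-category whose objects are the pairs $(j,x)$ with $x$ an object of $d(j)$, and whose hom $(n-1)$-categories are
\[\hom_G\big((j,x),(j',x')\big)=\coprod_{u\colon j\to j'}\hom_{d(j')}(u_*x,x').\]
For $j\in J$, let $G_{/j}=G\times_JJ_{/j}$. Its objects are the pairs $(u\colon j'\to j,x)$ with $x$ an object of $d(j')$. Both $G$ and $G_{/j}$ are gaunt, because $J$ and the objects of $\Theta_n$ are. The assignment $(u,x)\mapsto u_*x$ extends to an $n$-functor $\rho_j\colon G_{/j}\to d(j)$, strictly natural in $j$. We take the span
\[G\longleftarrow\coprod_{j\in J}G_{/j}\xrightarrow{\ \amalg\rho_j\ }\coprod_{j\in J}d(j),\]
which is strictly functorial in $A$.

\emph{Proof of (1).} The $n$-functor $\rho_j$ has a section $s$, given by $y\mapsto(\id_j,y)$, and
\[\hom_{G_{/j}}\big((u,x),sy\big)=\hom_{d(j)}(u_*x,y).\]
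So there is a strict adjunction $\rho_j\dashv s$ whose counit is the identity. Its unit is an $n$-functor $G_{/j}\times[1]\to G_{/j}$. The classifying space functor preserves finite products, since $\Theta_n$ is a strict test category \cite{CM}. Hence $|G_{/j}|\simeq|d(j)|$, which is contractible.

For $X$ in $\cX$, cartesian closure turns $\rho_j\dashv s$ into an adjunction $s^*\dashv\rho_j^*$ between the underlying $(\infty,1)$-categories of $X^{G_{/j}}$ and $X^{d(j)}$. Its counit is invertible, so $\rho_j^*$ is fully faithful. On spaces of objects it therefore induces an inclusion of components $\Map(d(j),X)\to\Map(G_{/j},X)$. Thus $\rho_j$ is an epimorphism.

\emph{Proof of (2).} For $c\colon\theta\to G$ with $\theta\in\Theta_n$, let $\ell(c)\in J$ be the image of the last object of $\theta$. Lifts of $c$ to $G_{/j}$ correspond to arrows $\ell(c)\to j$, so
\[\Map(\theta,G_{/j})\cong\coprod_{c\colon\theta\to G}J(\ell(c),j),\]
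naturally in $j$. The homotopy colimit of a corepresentable functor is contractible. Hence $G\simeq\colim_jG_{/j}$ in $\cP(\Theta_n)$, and therefore in $\cX$. We define $r_A$ as the natural map
\[G\simeq\colim_{j\in J}G_{/j}\xrightarrow{\ \colim\rho_j\ }\colim_{j\in J}d(j)\simeq\gamma A.\]
For $X$ in $\cX$, the map $\Map(\gamma A,X)\to\Map(G,X)$ is the limit of the inclusions of components $\Map(d(j),X)\to\Map(G_{/j},X)$. It is thus the inclusion of those maps whose restriction to each $G_{/j}$ factors through $\rho_j$, as desired.
\end{proof}

\end{document}
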